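\documentclass[oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=0.72\paperwidth]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ent}{\mathcal H_N}
\newcommand{\SN}{\mathcal S_N}
\newcommand{\FI}{\mathcal I_N}
\newcommand{\WN}{\mathcal W_N}
\newcommand{\EN}{\mathcal E_N}
\newcommand{\QN}{\mathbb Q_{N,\theta}}
\newcommand{\ZN}{Z_{N,\theta}}
\newcommand{\Act}{\mathcal A}
\newcommand{\PN}{\mathcal P_N}
\newcommand{\Tube}{\operatorname{Tube}}
\newcommand{\Cube}{\operatorname{Cube}}
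\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Failure of the Vlasov Limit for 3D Riesz Gases]
{Failure of the Vlasov Limit and Derivation of the Euler Equations for 3D Riesz Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q83, 35Q31, 82C22, 82C40}
\keywords{Riesz gas, mean-field limit, local equilibrium, incompressible Euler equations, modulated Gibbs measure}

\begin{abstract}
We study Newton's system with velocity noise on $\T^3$ for the repulsive Riesz potential $|x|^{-s}$, without cutoff. Its mean-field limit has been established only for $s<2$, where the force is integrable. We prove that the limit is false for $2<s<5/2$. Binary collisions put the gas in local equilibrium, and the first marginal cannot converge to a smooth solution of the Vlasov--Fokker--Planck equation unless that solution is a local Maxwellian. Combining local equilibrium with the modulated Gibbs measure of Feng--Wang \cite{FW}, we then derive the incompressible Euler equations at positive temperature in a supercritical scaling, for $2\le s<5/2$ and as long as the Euler solution is smooth. The noise may vanish as a small power of $N$.
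\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Riesz gases and their macroscopic equations}

Consider $N$ particles in $\Omega=\T^3\times\R^3$, where $\T^3=\R^3/\mathbb Z^3$, moving according to
\begin{equation}\label{eq:SDE}
\begin{cases}
\dd X_i=V_i\dd t,\\
\displaystyle \dd V_i=\frac{\lambda}{N}\sum_{j\ne i}K(X_i-X_j)\dd t+\sqrt{2\nu}\dd B_i,\qquad i=1,\dots,N.
\end{cases}
\end{equation}
The $B_i$ are independent standard Brownian motions. The force is $K=-\nabla g$, where $g$ is the periodic Riesz potential of exponent $s\in(0,3)$,
\begin{equation}\label{eq:riesz}
g=c_s\int_0^\infty(\mathsf G_r-1)\,r^{(1-s)/2}\dd r .
\end{equation}
Here $\mathsf G_r$ is the heat kernel of $\T^3$, and $c_s>0$ is chosen so that $g(x)-|x|^{-s}$ is smooth near the origin. We write $f_N(t)$ for the joint density of the particles, always assumed symmetric, and $f_{N,k}(t)$ for its marginals.

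The choice $\lambda=1$ is the mean-field scaling. The expected limit is then the Vlasov--Riesz--Fokker--Planck equation
\begin{equation}\label{eq:vlasov}
\partial_tf+v\cdot\nabla_xf+(K*\rho_f)\cdot\nabla_vf=\nu\Delta_vf,\qquad \rho_f=\int_{\R^3}f\dd v,
\end{equation}
in the sense of propagation of chaos, that is, $f_{N,k}(t)\rightharpoonup f(t)^{\otimes k}$. The field $K*\rho_f=-g*\nabla\rho_f$ makes sense for every $s<3$, and without noise the limit holds in this whole range for monokinetic data \cite[Appendix]{Serfaty}. For general data, deriving the Vlasov--Riesz equation is a long-standing problem \cite{Rsurvey}. With noise, the results of Feng--Wang \cite{FW} and Jiang--Wu \cite{JW1,JW2} cover tensorized data for $s<3/2$ and suitably prepared data for $s<2$. To our knowledge, nothing was known for $s\ge2$.

When $\lambda\to\infty$ the scaling is called supercritical. The strong repulsion keeps the density uniform, and for monokinetic data the limit is the incompressible Euler system \cite{HI,R,RSlake}
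\begin{equation}\label{eq:euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0 .
\end{equation}
Those results require the kinetic temperature to vanish in the limit.

This article treats both questions beyond the exponent $s=2$. Two particles are strongly deflected when they pass within distance $\eps=(\lambda/N)^{1/s}$, and a given particle should have about $N\eps^2$ such collisions per unit time. For $\lambda=1$ this number is $N^{1-2/s}$. We show that these collisions do take place and that they govern the limit.

\subsection{Main results}

We assume throughout that
\begin{equation}\label{eq:range}
2\le s<\frac52,\qquad \lambda=N^a,\quad 0\le a<\frac{5-2s}{6},\quad (s,a)\ne(2,0),\qquad N^{-\gamma}\le\nu\le\nu_0 .
\end{equation}
Here $\nu_0$ is any constant, $\nu$ may depend on $N$, and $\gamma>0$ is given by
\[
1000\,\gamma=\min\Big\{\frac{1-a}{s}-\frac13,\ \ 1-\frac{2(1-a)}{s},\ \ \frac{5-2s}{3}-2a\Big\}.
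\]
Let $\mu_N=\frac1N\sum_i\delta_{x_i}$. The modulated energy relative to a bounded probability density $\rho$ is
\[
\WN(\rho)=\frac12\iint_{x\ne y}g(x-y)\dd(\mu_N-\rho)(x)\dd(\mu_N-\rho)(y),
\]
and we abbreviate $\WN=\WN(1)=\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j)$. The normalized relative entropy is $\Ent(F|G)=\frac1N\int F\log(F/G)$. Our initial laws have bounded entropy and energy per particle:
\begin{equation}\label{eq:initial}
\sup_N\Big(\frac1N\int f_N^0\log f_N^0+\E_{f_N^0}\big[|v_1|^2+\lambda\WN\big]\Big)<\infty .
\end{equation}

\begin{definition}[Modulated Gibbs measure \cite{FW}]
Let $\theta>0$, and let $f$ be a probability density on $\Omega$ with $\rho_f$ bounded. We set
\[
\QN(f)=\frac1{\ZN}\exp\Big(-\frac{\lambda N}{\theta}\WN(\rho_f)\Big)f^{\otimes N},
\]
where $\ZN$ makes the total mass equal to one.
\end{definition}

Partition $\T^3$ into cubes $\Lambda$ of side $L=1/\lfloor N^{1/3-\gamma}\rfloor$. Let $n_\Lambda(t)$ be the number of particles in $\Lambda$, and let $\pi_\Lambda(t)$ be the empirical distribution of their velocities. Empty cubes are omitted from all sums. A \emph{collision sphere} is a set of pairs $(v,v_*)$ with prescribed values of $v+v_*$ and $|v-v_*|$. It is classical that $\pi\otimes\pi$ is invariant under the rotations of these spheres only when $\pi$ is a Maxwellian, possibly degenerate \cite{CIP}. Our first result therefore says that the gas is in local equilibrium.

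\begin{theorem}[Local equilibrium]\label{thm:local}
Assume \eqref{eq:range} and \eqref{eq:initial}. Let $b\in C_c(\R^3\times\R^3)$ have mean zero on every collision sphere. Then for every $T>0$,
\[
\lim_{N\to\infty}\int_0^T\E\sum_\Lambda\frac{n_\Lambda(t)}{N}\,\big|\langle\pi_\Lambda(t)\otimes\pi_\Lambda(t),b\rangle\big|\dd t=0 .
\]
\end{theorem}

The noise in \eqref{eq:SDE} acts separately on each particle and has at most unit strength on the macroscopic time scale. It does not by itself drive the velocities to a Maxwellian. The equilibrium comes from the Hamiltonian collisions, and this rules out \eqref{eq:vlasov}.

\begin{theorem}[Failure of the Vlasov limit]\label{thm:failure}
Let $\lambda=1$, $2<s<5/2$, $\nu\ge N^{-\gamma}$ and $\nu\to\nu_\infty\in[0,\infty)$. Let $f$ be a smooth probability solution of \eqref{eq:vlasov} on $[0,T]$ with diffusion coefficient $\nu_\infty$, whose derivatives of order at most two have uniform Gaussian decay in $v$. Assume \eqref{eq:initial} and $\Ent(f_N^0|f_0^{\otimes N})\to0$. Both conditions hold for $f_N^0=f_0^{\otimes N}$ and for $f_N^0=\QN(f_0)$.

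If $f_{N,1}(t)\rightharpoonup f(t)$ for every $t\in[0,T]$, then $f(t,x,\cdot)$ is a multiple of a Maxwellian for every $(t,x)$. In particular, unless $f_0$ is a local Maxwellian, the mean-field limit fails on every time interval $[0,T]$.
\end{theorem}

For example, take $f_0=f_0(v)$ smooth, compactly supported and independent of $x$. Then \eqref{eq:vlasov} reduces to the heat equation in $v$, and the particles do not follow it. Together with the positive results for $s<2$, Theorem \ref{thm:failure} identifies $s=2$ as the threshold for the kinetic mean-field limit.

In the supercritical scaling we can determine the limit. Write $\mathcal M_{u,\theta}=(2\pi\theta)^{-3/2}e^{-|v-u(x)|^2/2\theta}$.

\begin{theorem}[Euler limit at positive temperature]\label{thm:euler}
Assume \eqref{eq:range} with $a>0$. Let $u$ be a smooth solution of \eqref{eq:euler} on $[0,T]\times\T^3$. Let $\theta_0>0$, $\theta(t)=\theta_0+2\nu t$ and $f_t=\mathcal M_{u(t),\theta(t)}$. Suppose that $\Ent(f_N^0|\mathbb Q_{N,\theta_0}(f_0))\to0$, which holds in particular for $f_N^0=f_0^{\otimes N}$. Then
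\[
\sup_{t\le T}\Big[\Ent\big(f_N(t)\,\big|\,\mathbb Q_{N,\theta(t)}(f_t)\big)+\Ent\big(f_N(t)\,\big|\,f_t^{\otimes N}\big)\Big]\longrightarrow0 .
\]
Consequently $\|f_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\to0$ for every $k$, uniformly on $[0,T]$.
\end{theorem}

\begin{remark}[What is not proved]
Our argument needs some noise, although it may vanish. It does not cover $5/2\le s<3$. It also misses the endpoint $s=2$, $\lambda=1$, where one expects a Boltzmann operator in the limit. For $\lambda=1$ we prove local equilibrium, but we do not derive the compressible Euler--Riesz system that it suggests.
\end{remark}

We now describe the proofs. The modulated Gibbs measure of Feng--Wang \cite{FW} is the reference law in Theorem \ref{thm:euler}. The first ingredient of Theorem \ref{thm:local} is Lemma \ref{lem:cavity}, which shows that over a short time window the influence of two tagged particles on all the others can be removed at entropy cost $o(1)$. This holds conditionally on the data, so it applies even on the rare event that the two particles are about to collide. It is the only reason for the restriction $s<5/2$.

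The second ingredient is a bound on the Fisher information in the velocities. A change of velocity before or after a collision changes the impact parameter, and the velocities leading to a collision form a thin tube of logarithmic capacity. Hence the probability of a colliding pair, incoming or outgoing, is determined by the pair statistics in a cube (Lemma \ref{lem:tube}). The dynamics maps incoming pairs to outgoing ones, so those statistics must be invariant under scattering.

\subsection{Related works}

The mean-field limit for Lipschitz forces goes back to Dobrushin \cite{Dob}; see \cite{Szn} for propagation of chaos. For singular forces without cutoff we mention Hauray--Jabin \cite{HJ}, the duality method of Bresch--Duerinckx--Jabin \cite{BDJ}, and its extensions by Duerinckx--Jabin \cite{DJ} and Nam--Nguyen \cite{NN}. With velocity noise, Bresch--Jabin--Soler \cite{BJS} introduced weighted BBGKY estimates. Feng--Wang \cite{FW} reached the three-dimensional Coulomb force by applying them to modulated Gibbs data, using the partition-function bounds of Wang--Zhao \cite{WZ}. Jiang--Wu \cite{JW1,JW2} added rates and long times. All these works need a locally integrable force. In the physics literature, Gabrielli--Joyce--Marcos \cite{GJM} argued that integrability of the force is the criterion for collisionless behavior. Theorem \ref{thm:failure} confirms this prediction just above the threshold.

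The supercritical limit was introduced by Han-Kwan--Iacobelli \cite{HI}, following Brenier's work on the quasineutral limit \cite{Bre}. Rosenzweig \cite{R} and Rosenzweig--Serfaty \cite{RSlake} enlarged the range of scalings and of potentials. Our Gronwall argument combines theirs with the modulated free energy of Bresch--Jabin--Wang \cite{BJW}, whose link to modulated Gibbs measures is explained in \cite{RSlsi}. The new term at positive temperature is the kinetic stress, which Theorem \ref{thm:local} controls.

Theorem \ref{thm:local} plays the role of the one-block estimate of Guo--Papanicolaou--Varadhan \cite{GPV} in Yau's relative entropy method \cite{Yau}. Olla--Varadhan--Yau \cite{OVY} derived the Euler equations for a dense Hamiltonian system with bounded velocities. Their noise exchanges momenta, is infinitely fast on the macroscopic time scale, and enforces local equilibrium itself. Deng--Hani--Ma \cite{DHM} derived fluid equations from deterministic hard spheres by passing through the Boltzmann equation, with a very slowly diverging collision rate. Here the gas is dilute, the potential has long range, and the collision rate is a power of $N$. The removal of tagged particles is a dynamical form of the cavity method \cite{MPV}.

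\section{Modulated Gibbs measure and entropy bounds}\label{sec:gibbs}

We fix the notation
\[
M=N^\gamma,\qquad \ell=N^{-1/3},\qquad \eps=(\lambda/N)^{1/s},\qquad \eta=\eps/\ell .
\]
Thus $L$ is comparable to $M\ell$, and $\lambda N^{s/3-1}=\eta^s$. The definition of $\gamma$ gives
\begin{equation}\label{eq:small}
\max\big\{\eta,\ \ell^3/\eps^2,\ \eta^{2s}/\ell\big\}\le M^{-1000},\qquad \nu\ge M^{-1}.
\end{equation}
Constants in $\lesssim$ do not depend on $N$. We often use the entropy inequality
\begin{equation}\label{eq:DV}
\E_FY\le N\Ent(F|G)+\log\E_Ge^Y .
\end{equation}

\subsection{Partition-function estimates}

For $s\ge3/2$ the partition function is not bounded in $N$, but the following subexponential bound is enough for us. The lemma is standard.

\begin{lemma}\label{lem:lower}
For a bounded probability density $\rho$ there are $c,C>0$ such that
\[
\WN(\rho)\ge c\sum_{0<|k|\le1/\ell}|k|^{s-3}|\widehat\mu_N(k)-\widehat\rho(k)|^2-CN^{s/3-1}.
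\]
\end{lemma}

\begin{proof}
Split \eqref{eq:riesz} at $r=\ell^2$. Up to a constant of size $\ell^{3-s}$, the first part is a nonnegative kernel with integral $O(\ell^{3-s})$. It contributes at least $-C\ell^{3-s}$. The second part has nonnegative Fourier coefficients, bounded below by $c|k|^{s-3}$ for $0<|k|\le1/\ell$. Restoring its diagonal costs $O(\ell^{-s}/N)$.
\end{proof}

\begin{proposition}\label{prop:partition}
We have $0\le\log\ZN\le CN\eta^s$ and $\E_{\QN}\WN(\rho_f)\le0$. Moreover,
\[
\Ent(f^{\otimes N}|\QN)+\Ent(\QN|f^{\otimes N})\le C\eta^s,
\]
and for every probability density $F$,
\begin{equation}\label{eq:free}
\Ent(F|\QN)=\Ent(F|f^{\otimes N})+\frac\lambda\theta\,\E_F\WN(\rho_f)+\frac{\log\ZN}{N}.
\end{equation}
\end{proposition}

\begin{proof}
Since $g$ is positive definite, $\E_{f^{\otimes N}}\WN(\rho_f)=-\frac1{2N}\int(g*\rho_f)\rho_f\le0$. Jensen's inequality gives $\ZN\ge1$, and Lemma \ref{lem:lower} gives the upper bound. Identity \eqref{eq:free} follows from the definition. Taking $F=f^{\otimes N}$ and then $F=\QN$ in it, and using Lemma \ref{lem:lower} again, yields the other claims.
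\end{proof}

Together with \eqref{eq:DV}, this shows that the initial laws named in Theorems \ref{thm:failure} and \ref{thm:euler} satisfy the hypotheses of those theorems.

\subsection{Entropy and Fisher information}

Set
\[
\SN(t)=\frac1N\int f_N\log f_N,\qquad \FI(t)=4\int\big|\nabla_{v_1}\sqrt{f_N}\big|^2 .
\]

\begin{lemma}\label{lem:basic}
Under \eqref{eq:range} and \eqref{eq:initial}, the system \eqref{eq:SDE} has a unique global solution, and
\begin{equation}\label{eq:entropy}
\SN(t)+\nu\int_0^t\FI\le\SN(0).
\end{equation}
On $[0,T]$, the quantities $\E|V_1|^2$, $\lambda\E\WN$ and $\Ent(f_N|\mathcal M_{0,1}^{\otimes N})$ are bounded, and $\int_0^T\FI\lesssim M$.
\end{lemma}

\begin{proof}
By It\^o's formula, the energy $\frac1{2N}\sum_i|V_i|^2+\lambda\WN$ is a local martingale plus $3\nu t$. It is bounded below and blows up when two positions coincide. Hence positions never coincide, the solution is global, and Lemma \ref{lem:lower} bounds both parts of the energy. Inequality \eqref{eq:entropy} holds for smooth truncations of $g$. The truncated and true processes agree until two particles enter the truncated region, so it passes to the limit by lower semicontinuity. Finally, the second moment bounds $\SN$ from below, and $1/\nu\le M$.
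\end{proof}

\subsection{Spatial estimates}

\begin{lemma}\label{lem:spatial}
Let $t\le T$ and $\sigma\in\R$, and set $\tilde x_i=X_i(t)+\sigma V_i(t)$. The following bounds are uniform in $t$ and $\sigma$.
\begin{enumerate}
\item Let $U\subset\T^3$ be either a deterministic set or a random union of cubes $\Lambda$, with $|U|\le\delta<1/2$. The expected proportion of the points $\tilde x_i$ in $U$ is $O(1/|\log\delta|)$.
\item The probability that another particle lies within distance $\ell/M$ of $X_1(t)$ is $O(1/\log M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply \eqref{eq:DV} with $G=\mathcal M_{0,1}^{\otimes N}$, under which the $\tilde x_i$ are independent and uniform. For (1), take $Y=|\log\delta|\max_U\#\{i:\tilde x_i\in U\}$. There are at most $2^N$ unions of cubes, so $\E_Ge^Y\le4^N$. For (2), let $Y$ be $\log M$ times the number of $i$ having a neighbor $j<i$ within distance $\ell/M$. Given $x_1,\dots,x_{i-1}$, this has probability $O(M^{-3})$, so $\E_Ge^Y\le C^N$. The same bound holds for neighbors $j>i$.
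\end{proof}

\section{Collision estimates}\label{sec:collision}

In this section we assume \eqref{eq:range} and \eqref{eq:initial}, and we set
\[
\tau=M^3\ell,\qquad R=M^{-60}\ell .
\]
Each $t\in[\tau,T-\tau]$ is the center of a \emph{window} $[t-\tau,t+\tau]$. We write $z_i=(x_i,v_i)$ for the state at time $t-\tau$. A quantity depending on $t$ is \emph{negligible} if the integral of its absolute value over $t$ tends to zero. Constants may depend on a velocity bound $A\ge1$, which is fixed as $N\to\infty$.

\subsection{Removing one or two particles}

Let $J=\{1\}$ or $J=\{1,2\}$ be the set of \emph{tagged} labels. The tagged data are \emph{admissible} if $|v_i|\le A$ for $i\in J$ and, in the case of a pair,
\[
|v_1-v_2|\ge1/A,\qquad \tau/A\le|x_1-x_2|\le A\tau .
\]
Their \emph{isolated motion} $\xi=(\xi_i)_{i\in J}$ is the straight line for one particle. For a pair it is the solution of Newton's equations with potential $\eps^s|y|^{-s}$ and no noise. The \emph{cavity} is the system \eqref{eq:SDE} with the tagged particles deleted, started from $(z_k)_{k\notin J}$ at time $t-\tau$.

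For paths of the untagged particles, in the cavity or in the true system, define
\[
\Act(r)=\sup_{\rho\ge M\tau}\frac1{N\rho^3\tau}\sum_{k\notin J}\int_{t-\tau}^r(1+|V_k|^2)\,\one_{|X_k-x_1|\le\rho}\dd r' .
\]
Let $r_\Act$ be the first time at which $\Act=M$, or $t+\tau$ if there is none in the window. Let $r_\xi$ be the first time at which some untagged particle is within distance $R$ of some $\xi_i$. We call the paths \emph{crowded} if $\Act(t+\tau)\ge M$, \emph{blocked} if $r_\xi\le r_\Act$, and \emph{clear} if they are neither. Since $N(M\tau)^3=M^{12}$, we always have
\begin{equation}\label{eq:action}
\sum_{k\notin J}\int_{t-\tau}^{r_\Act}(1+|V_k|^2)\,\one_{|X_k-x_1|\le M\tau}\dd r\le M^{16}\ell .
\end{equation}

\begin{lemma}[Decoupling]\label{lem:cavity}
Fix a state at time $t-\tau$ with admissible tagged data. The true system and the cavity can be coupled so that the following holds up to time $\min(r_\Act,r_\xi)$, with probability $1-o(1)$ uniformly in the state. The untagged particles coincide with the cavity, and
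\[
|X_i-\xi_i|\le M^{-300}\ell,\qquad |V_i-\xi_i'|\le M^{-300},\qquad i\in J .
\]
For a pair, $(X_1-X_2)\times(V_1-V_2)$ also stays within $M^{-300}\eps$ of its initial value.
\end{lemma}

\begin{proof}
Consider an auxiliary system in which the tagged particles feel all forces but exert none on the untagged ones. Its untagged particles form the cavity. Stop both systems at $\min(r_\Act,r_\xi)$, or earlier if a tagged particle moves a distance $R/2$ away from $\xi$. Divide the untagged particles into those within $M\tau$ of $x_1$ and those in dyadic shells around this ball. Up to the stopping time, \eqref{eq:action} and $2\le s<5/2$ give, for $i\in J$,
\begin{align}
\sum_{k\notin J}\int\eps^s|K(X_i-X_k)|\dd r&\lesssim\eps^s\Big(\frac{M^{16}\ell}{R^{s+1}}+MN\tau(M\tau)^{2-s}\log N\Big)\lesssim M^{226}\eta^s,\label{eq:force}\\
\frac1\nu\sum_{k\notin J}\int\eps^{2s}|K(X_i-X_k)|^2\dd r&\lesssim M\eps^{2s}\Big(\frac{M^{16}\ell}{R^{2s+2}}+MN\tau(M\tau)^{1-2s}\Big)\lesssim M^{437}\frac{\eta^{2s}}{\ell}.\label{eq:cost}
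\end{align}
The two systems differ only by the drift that the tagged particles exert on the others. By Girsanov's theorem, \eqref{eq:cost} and \eqref{eq:small}, the relative entropy of their stopped path laws is $o(1)$. Pinsker's inequality then provides a coupling under which they agree with probability $1-o(1)$.

It remains to follow the tagged particles in the auxiliary system. With probability $1-o(1)$, their Brownian increments over the window are at most $M\sqrt\tau$. Let $e_i(r)$ be the increment of $V_i$ due to everything except the mutual potential $\eps^s|y|^{-s}$. By \eqref{eq:force} and \eqref{eq:small},
\begin{equation}\label{eq:kick}
\frac{\tau}{\eps}\sup|e_i|\lesssim M^{229}\eta^{s-1}+M^{11/2}(\ell^3/\eps^2)^{1/2}\lesssim M^{-400}.
\end{equation}
This proves the claim for one particle and for the center of mass of a pair.

Let $y=\xi_1-\xi_2$, so that $y''=2s\eps^sy/|y|^{s+2}$. The quantity $|y'|^2+4\eps^s|y|^{-s}$ is conserved and comparable to $1$, and it bounds $\frac12(|y|^2)''$ from below. If $r_*$ is the time of closest approach, it follows that
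\begin{equation}\label{eq:distance}
|y(r)|\gtrsim\eps+|r-r_*|,
\end{equation}
and that $|r-r_*|\lesssim\tau$ on the window.

Write $Y=X_1-X_2=y+\Delta$ and $\Delta'=P+e$, where $e=e_1-e_2$ and $P$ is the accumulated difference of the mutual forces. Set
\[
q=\eps^{-1}|\Delta-(r-r_*)P|+|P|,\qquad\text{so that}\qquad |\Delta|\le(\eps+|r-r_*|)\,q .
\]
While $q$ is small, \eqref{eq:distance} gives $|P'|\lesssim\eps^s(\eps+|r-r_*|)^{-s-1}q$. Therefore
\[
q'\lesssim\eps^{-1}|e|+\eps^{s-1}(\eps+|r-r_*|)^{-s}q .
\]
The last coefficient has bounded integral, so $q\lesssim M^{-400}$ by \eqref{eq:kick}. This yields the bounds on positions and velocities, and shows that the deviation $R/2$ is never reached. Finally, the mutual force is central, so $(Y\times(Y'-e))'=-Y'\times e$. With \eqref{eq:kick}, this controls the angular momentum.
\end{proof}

For any event $E$ concerning the untagged paths, the lemma implies
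\begin{equation}\label{eq:transfer}
\PP_{\mathrm{cav}}(\text{crowded or }E)\le\PP_{\mathrm{true}}(\text{crowded or }E)+\PP_{\mathrm{cav}}(\text{blocked})+o(1).
\end{equation}
To bound the probability of being blocked, we use that the cavity does not depend on the tagged velocities. Adding $h\in\R^3$ to these velocities changes $\xi_i$ into $\xi_i^h(r)=\xi_i(r)+(r-t+\tau)h$.

\begin{lemma}\label{lem:swept}
Fix admissible tagged data and paths of the untagged particles. Suppose that no untagged particle starts within distance $\ell/M$ of a tagged one. Then the set of $|h|\le2A$ for which the paths are blocked for $\xi^h$ has volume $O(M^{-44})$.
\end{lemma}

\begin{proof}
Measure time from the start of the window, and let $r_0=M^{-20}\ell$. To meet $\xi_i^h$ before time $r_0$, a particle must travel a distance $\ell/2M$ near $x_1$. This requires $\int|V_k|^2\ge M^{18}\ell/4$, which \eqref{eq:action} excludes.

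Suppose then that particle $k$ meets $\xi_i^h$ at a time in $[r_0,r_\Act]$. The function $\phi=(2-|X_k-\xi_i^h|/R)_+$ reaches the value $1$, so
\[
1\le\int_{r_0/2}^{r_\Act}\Big(|\phi'|+\frac{2\phi}{r_0}\Big)\dd r\lesssim\frac1R\int_{r_0/2}^{r_\Act}(1+|V_k|)\,\one_{|X_k-\xi_i^h|\le2R}\dd r .
\]
At each time, the indicator is supported on a set of $h$ of volume $O(R^3/r_0^3)$, and it vanishes unless $|X_k-x_1|\le M\tau$. Integrate in $h$ and sum over $k$. By \eqref{eq:action}, the volume is $O(R^2r_0^{-3}M^{16}\ell)=O(M^{-44})$.
\end{proof}

Let $\beta_0(h)$ be the probability that the cavity is blocked for $\xi^h$, extended by zero for $|h|>2A$. Then $\|\beta_0\|_{L^{3/2}}\lesssim M^{-29}$. H\"older's and Sobolev's inequalities give
\begin{equation}\label{eq:sobolev}
\int_{\R^3}\beta_0\,\phi^2\dd h\lesssim M^{-29}\int_{\R^3}|\nabla\phi|^2\dd h,\qquad \phi\in H^1(\R^3).
\end{equation}

\subsection{Most particles move freely}

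\begin{lemma}\label{lem:crowded}
In the true system, the following events have probability $o(1)$, uniformly in $t$:
\begin{enumerate}
\item $\Act(t+\tau)\ge M$, even when all labels are included in $\Act$;
\item more than $M^{13}$ of the points $x_k$ lie within distance $M\tau$ of $x_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The random measure $\mathfrak m=(N\tau)^{-1}\sum_k\int_{t-\tau}^{t+\tau}(1+|V_k|^2)\delta_{X_k}\dd r$ has bounded expected mass. On the event (1), its Hardy--Littlewood maximal function is at least $cM$ on the whole cube containing $x_1$. By the weak-type maximal inequality, the union of all such cubes has volume $O(\mathfrak m(\T^3)/M)$. This is at most $M^{-1/2}$ with probability $1-o(1)$, and Lemma \ref{lem:spatial}(1) applies. For (2), argue in the same way with $\frac1N\sum_k\delta_{x_k}$.
\end{proof}

We extrapolate the positions to the center of the window from both ends:
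\[
x_k^\inn=x_k+\tau v_k,\qquad x_k^\out=X_k(t+\tau)-\tau V_k(t+\tau).
\]
Define $n_\Lambda^\inn,\pi_\Lambda^\inn$ from the points $x_k^\inn$ and the velocities at time $t-\tau$. Define $n_\Lambda^\out,\pi_\Lambda^\out$ likewise at time $t+\tau$. Call the label $k$ \emph{steady} if
\begin{itemize}
\item $x_k^\inn$, $X_k(t)$ and $x_k^\out$ lie in the same cube;
\item $x_k^\inn$ is at distance at least $\sqrt M\ell$ from the boundary of that cube;
\item the velocity of particle $k$ varies by at most $1/M$ over the window.
\end{itemize}

\begin{lemma}\label{lem:steady}
The probability that the label $1$ is not steady is negligible.
\end{lemma}

\begin{proof}
Take $J=\{1\}$. The event $|v_1|>A$ has probability $O(A^{-2})$, and we let $A\to\infty$ at the end. By Lemma \ref{lem:spatial}, we may discard the events that $x_1$ has a neighbor within $\ell/M$ and that $x_1^\inn$ is within $\sqrt M\ell$ of a cube boundary.

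Apply \eqref{eq:sobolev} to $\sqrt{f_N(t-\tau)}$ in the variable $v_1$. The cavity is then blocked with probability $O(M^{-29}\FI(t-\tau))$, which is negligible by Lemma \ref{lem:basic}. By \eqref{eq:transfer} and Lemma \ref{lem:crowded}, it is also crowded with negligible probability. When it is clear, Lemma \ref{lem:cavity} shows that particle $1$ is steady with probability $1-o(1)$.
\end{proof}

Choose $\delta_N\to0$, with $\delta_N\ge1/M$, such that the time integral of the probability in Lemma \ref{lem:steady} is $o(\delta_N)$. Call a cube \emph{stable} if it contains $n\ge M$ steady labels, and at most $\delta_Nn$ other labels have one of their three points in it. The unstable cubes contain at most $ML^{-3}+3N'/\delta_N$ steady labels, where $N'$ is the number of labels that are not steady. Since $ML^{-3}\lesssim N/M^2$, we obtain the following two facts.
\begin{enumerate}
\item[(S1)] The unstable cubes contain a negligible expected proportion of each of the three families of points.
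\item[(S2)] In a stable cube, $n_\Lambda^\inn$, $n_\Lambda(t)$ and $n_\Lambda^\out$ agree up to a factor $1+O(\delta_N)$. The three velocity distributions agree up to $O(\delta_N)$ in the bounded Lipschitz metric. Both statements survive the deletion of two labels.
\end{enumerate}
For $J=\{1,2\}$ and paths of the untagged particles, call $\Lambda$ \emph{conserved} if, counting untagged labels only, $n_\Lambda^\inn\ge M/2$ and the incoming and outgoing quantities agree as in (S2). A stable cube is conserved.

\subsection{From tubes to cubes}

Let $\sharp\in\{\inn,\out\}$. In this subsection $z_i=(x_i,v_i)$ denotes the state at time $t-\tau$ if $\sharp=\inn$, and at time $t+\tau$ if $\sharp=\out$. For a nearby pair, regard $x_1-x_2$ as a vector of $\R^3$ and define
\[
w_0=\mp\frac{x_1-x_2}{\tau},\qquad y=x_1-x_2\pm\tau(v_1-v_2),
\]
with the upper signs for $\sharp=\inn$. Then $y=x_1^\sharp-x_2^\sharp$ and $v_1-v_2=w_0\pm y/\tau$. The vector $w_0$ does not depend on $v_2$, and $y$ is an affine function of $v_2$ with slope $\mp\tau$. We use the coordinates
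\[
\sigma=\frac{y\cdot w_0}{\ell|w_0|}\in\R,\qquad \beta=\frac{y\times w_0}{\eps}\in w_0^\perp,\qquad\text{for which}\qquad \dd y=\frac{\ell\eps^2}{|w_0|^2}\dd\sigma\dd\beta .
\]
In both cases $\eps\beta=(x_1-x_2)\times(v_1-v_2)$ is the angular momentum.

Let $\Lambda$ be the cube containing $x_1^\sharp$, and let $n$ be the number of labels $k\ne2$ with $x_k^\sharp\in\Lambda$. Let $\Phi(\sigma,\beta)\ge0$ be a bounded function, which may also depend on all coordinates \emph{except} $v_2$. We assume that $\Phi$ vanishes unless
\begin{equation}\label{eq:support}
|\sigma|\le1,\qquad |\beta|\le2,\qquad 1/A\le|w_0|\le A .
\end{equation}
Define
\begin{align*}
\Tube^\sharp[\Phi]&=(N-1)\,\E\Big[\frac{L^3}{n}\,\frac{|w_0|^2}{\ell\eps^2}\,\Phi(\sigma,\beta)\Big],\\
\Cube^\sharp[\Phi]&=(N-1)\,\E\Big[\frac1n\,\one_{y\in x_1^\sharp-\Lambda}\iint\Phi\dd\sigma\dd\beta\Big].
\end{align*}
The first quantity counts pairs on a collision course. In the second, particle $2$ is chosen uniformly among the other particles of the cube of particle $1$. In particular $\Cube^\sharp[\Phi]\lesssim1$.

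\begin{lemma}\label{lem:tube}
The difference $\Tube^\sharp[\Phi]-\Cube^\sharp[\Phi]$ is negligible.
\end{lemma}

\begin{proof}
Let $B=B(0,2L)$, and let $\phi\in H^1(B)$ have mean $\bar\phi$. For any $m\ge0$ supported in $B$,
\begin{equation}\label{eq:poincare}
\int|\phi-\bar\phi|^2m\le C\,\big\||\cdot|^{-1}*m\big\|_\infty\int_B|\nabla\phi|^2 .
\end{equation}
Indeed, $|\phi-\bar\phi|\le C|\cdot|^{-2}*(\one_B|\nabla\phi|)$ on $B$, and $|\cdot|^{-2}*|\cdot|^{-2}=C|\cdot|^{-1}$. Thus \eqref{eq:poincare} follows from Schur's test for the kernel $\sqrt{m(y)}\,|y-y'|^{-1}\sqrt{m(y')}$.

Freeze all coordinates except $v_2$, and view $\phi=\sqrt{f_N}$ as a function of $y$. The two densities
\[
m_1=\frac{|w_0|^2}{\ell\eps^2}\Phi,\qquad m_2=L^{-3}\one_{x_1^\sharp-\Lambda}\iint\Phi\dd\sigma\dd\beta
\]
have the same mass. The first is $O(\ell^{-1}\eps^{-2})$ on a cylinder of length $2\ell$ and radius $O(\eps)$, so its Newton potential is $O(\ell^{-1}\log N)$. The potential of the second is $O(1/L)$. Comparing both with $\bar\phi$ through \eqref{eq:poincare}, we get
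\[
\Big|\Big(\int\phi^2m_1\Big)^{1/2}-\Big(\int\phi^2m_2\Big)^{1/2}\Big|^2\lesssim\frac{\log N}{\ell\tau^2}\int_B|\nabla_{v_2}\sqrt{f_N}|^2\dd y .
\]
Multiply by $(N-1)L^3/n$ and integrate over the frozen coordinates. Minkowski's inequality and the symmetry of $f_N$ give
\[
\big|\Tube^\sharp[\Phi]^{1/2}-\Cube^\sharp[\Phi]^{1/2}\big|^2\lesssim\frac{L^3\log N}{\ell\tau^2}\int|\nabla_{v_2}\sqrt{f_N}|^2\sum_{i\ne2}\frac{\one_{|x_i^\sharp-x_2^\sharp|\le2L}}{n_i}.
\]
Here $n_i$ counts the labels $k\ne2$ in the cube of $x_i^\sharp$. Each cube contributes at most $1$ to the sum, and only $O(1)$ cubes contribute. The right side is therefore $O(M^{-3}\log N\,\FI(t\mp\tau))$, which is negligible by Lemma \ref{lem:basic}.
\end{proof}

\subsection{Invariance under scattering}

Consider the rescaled two-body problem $y''=2sy/|y|^{s+2}$, with incoming velocity $w\ne0$ and angular momentum $\beta\in w^\perp\setminus\{0\}$. The outgoing velocity is $\mathcal R_\beta w$, where $\mathcal R_\beta$ is a rotation about $\beta$. Its angle $\vartheta(|w|,|\beta|)$ is continuous and lies in $(0,\pi)$.

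Fix continuous probability densities $\alpha$ on $\R$ and $\zeta$ on $\R^2$. We take $\alpha$ supported in $[-1,1]$, and $\zeta$ radial and supported in $1\le|\beta|\le2$. We write functions of two velocities in the variables $U=(v+v_*)/2$ and $w=v-v_*$, and set
\[
\mathcal K\varphi(U,w)=\int_{w^\perp}\varphi(U,\mathcal R_\beta^{-1}w)\,\zeta(\beta)\dd\beta .
\]
For a bounded function $G$ on probability measures, uniformly continuous in the bounded Lipschitz metric, let
\[
\PN(G,\varphi)=\E\sum_\Lambda\frac{n_\Lambda(t)}N\,G(\pi_\Lambda(t))\,\langle\pi_\Lambda(t)\otimes\pi_\Lambda(t),\varphi\rangle .
\]

\begin{proposition}\label{prop:invariance}
If $\varphi$ is continuous with compact support in $\{w\ne0\}$, then $\PN(G,\varphi)-\PN(G,\mathcal K\varphi)$ has time integral $o(1)$.
\end{proposition}

\begin{proof}
It suffices to prove, for $G\ge0$ and $\varphi\ge0$, that
\begin{equation}\label{eq:onesided}
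\PN(G,\varphi)\le\PN(G,\mathcal K\varphi)+\text{negligible}.
\end{equation}
To see this, choose $\varphi_0=\varphi_0(U,|w|)\ge|\varphi|$ and note that $\mathcal K\varphi_0=\varphi_0$. Apply \eqref{eq:onesided} to $\varphi_0\pm\varphi$, and use linearity in $G$.

Take $J=\{1,2\}$ and $A$ large in terms of the support of $\varphi$. Put $U_0=v_1-w_0/2$, and let $\pi$ be the velocity distribution of the $n$ labels counted above. Neither depends on $v_2$. Define
\[
\Phi^\inn=\alpha(\sigma)\zeta(\beta)\,G(\pi)\,\varphi(U_0,w_0),\qquad
\Phi^\out=\alpha(\sigma)\zeta(\beta)\,G(\pi)\,\varphi(U_0,\mathcal R_\beta^{-1}w_0).
\]
When $|y|\le2L$, the pair $(U_0,w_0)$ differs from $(U,w)$ by $O(L/\tau)=o(1)$. Hence (S1) and (S2) give, up to negligible terms,
\begin{equation}\label{eq:step0}
\Cube^\inn[\Phi^\inn]=\PN(G,\varphi),\qquad \Cube^\out[\Phi^\out]=\PN(G,\mathcal K\varphi).
\end{equation}

Given the state at time $t-\tau$, let $\xi^{\sigma,\beta}$ be the isolated motion obtained when $v_2$ is replaced by the velocity with coordinates $(\sigma,\beta)$. Let $q(\sigma,\beta)$ be the probability that the cavity is clear for $\xi^{\sigma,\beta}$ and that $\Lambda$ is conserved by the cavity. We set $q=0$ if $x_1^\inn$ is within $\sqrt M\ell$ of $\partial\Lambda$. The cavity does not see the tagged particles, so the function $q$ does not depend on $v_2$.

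\emph{Step 1: $\Cube^\inn[(1-q)\Phi^\inn]$ is negligible.}
Let $\mathbf P$ be the measure $(N-1)\,n^{-1}\one_{x_2^\inn\in\Lambda}\,f_N(t-\tau)$. It is symmetric in the labels $1$ and $2$. Under $\mathbf P$, an event that concerns one of these labels and is symmetric in all the others has at most its true probability. By Lemmas \ref{lem:spatial} and \ref{lem:crowded}, we may therefore assume that
\begin{itemize}
\item no untagged particle is within $\ell/M$ of $x_1$ or $x_2$;
\item at most $M^{13}$ particles are within $M\tau$ of $x_1$;
\item $x_1^\inn$ is not within $\sqrt M\ell$ of $\partial\Lambda$.
\end{itemize}
On the support of $\Phi^\inn$, both the actual data and the data of $\xi^{\sigma,\beta}$ are admissible.

Let $\xi$ be either $\xi^{\sigma,\beta}$ or the isolated motion of the actual pair. Freeze the positions, the untagged velocities and $v_1-v_2$. Varying $v_1$ then replaces $\xi$ by $\xi^h$. Bound $1/n$ by $1$ and apply \eqref{eq:sobolev}. The $\mathbf P$-probability that the cavity is blocked for $\xi$ is at most
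\[
CM^{-29}(N-1)\int\Big(|\nabla_{v_1}\sqrt{f_N}|^2+|\nabla_{v_2}\sqrt{f_N}|^2\Big)\one_{|x_1-x_2|\le A\tau}\,\one_{\#\{k:\,|x_k-x_1|\le M\tau\}\le M^{13}} .
\]
By symmetry, the factor $N-1$ becomes a sum over the label that is not differentiated. In either term this sum has at most $M^{13}$ nonzero entries. The bound is thus $O(M^{-16}\FI(t-\tau))$, which is negligible, uniformly in $(\sigma,\beta)$.

It remains to treat the event that the cavity is crowded or does not conserve $\Lambda$. This event does not involve $\xi^{\sigma,\beta}$, so we may apply \eqref{eq:transfer} with the actual pair. In the true system, the event implies that either the event (1) of Lemma \ref{lem:crowded} occurs or $\Lambda$ is unstable. Both have negligible $\mathbf P$-probability, by that lemma and (S1).

\emph{Step 2: $\Tube^\inn[q\Phi^\inn]\le\Tube^\out[\Phi^\out]+\mathrm{negligible}$.}
Condition on a state at time $t-\tau$ whose own coordinates $(\sigma,\beta)$ satisfy $q\Phi^\inn>0$. The isolated motion of the actual pair is then $\xi^{\sigma,\beta}$. We first compute the outgoing coordinates of this motion.

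Let $y(r)$ be its relative position. Since $|\beta|\le2$, the closest approach is $O(\eps)$. By \eqref{eq:distance}, $\int|r-r_*||y''|\dd r\lesssim\eps$, so
\[
y(r)=(r-r_*)\,y'(r)+O(\eps)\qquad\text{for all }r .
\]
Evaluate this at $r=t\mp\tau$. Because $|\sigma|\le1$, we find $|t-r_*|\lesssim\ell$. The relative velocities at the two ends of the window differ from the asymptotic ones by $O((\eps/\tau)^s)$. Angular momentum and total momentum are conserved. Hence
\begin{gather*}
\sigma^\out=\sigma+o(1),\qquad \beta^\out=\beta+o(1),\qquad w_0^\out=\mathcal R_\beta w_0+o(1),\\
U_0^\out=U_0+o(1),\qquad |x_1^\out-x_1^\inn|\lesssim\ell .
\end{gather*}

By Lemma \ref{lem:cavity}, with conditional probability at least $q-o(1)$, the true pair satisfies the same relations and the true untagged particles conserve $\Lambda$. On this event $x_1^\out\in\Lambda$, the count $n$ changes by a factor $1+o(1)$, and $\pi$ changes by $o(1)$. By uniform continuity, the integrand of $\Tube^\out[\Phi^\out]$ is then at least that of $\Tube^\inn[\Phi^\inn]$, minus $o(1)$ times that of $\Tube^\inn[\Phi^*]$. Here $\Phi^*$ is the indicator of \eqref{eq:support}.

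Outside this event the outgoing integrand is nonnegative. Taking expectations,
\[
\Tube^\inn[q\Phi^\inn]\le\Tube^\out[\Phi^\out]+o(1)\Tube^\inn[\Phi^*].
\]
The time integral of $\Tube^\inn[\Phi^*]$ is bounded by Lemma \ref{lem:tube}. This proves Step 2.

Combining \eqref{eq:step0}, the two steps and Lemma \ref{lem:tube}, we have, up to negligible terms,
\[
\PN(G,\varphi)=\Cube^\inn[q\Phi^\inn]=\Tube^\inn[q\Phi^\inn]\le\Tube^\out[\Phi^\out]=\Cube^\out[\Phi^\out]=\PN(G,\mathcal K\varphi).
\]
This is \eqref{eq:onesided}.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{thm:local}}

By continuity, $b$ vanishes on $\{w=0\}$. Multiplying by a cutoff in $|w|$, we may assume that it is supported in $\{w\ne0\}$.

On each collision sphere, $\mathcal K$ commutes with rotations. It multiplies spherical harmonics of degree $l$ by $\int P_l(\cos\vartheta)\zeta\dd\beta$, where $P_l$ is the Legendre polynomial. For $l\ge1$ this number has modulus less than one, uniformly for $|w|$ in a compact subset of $(0,\infty)$. Now $b$ is a uniform limit of finite sums of harmonics of degrees $l\ge1$, and $\mathcal K$ is a contraction in the supremum norm. Therefore $\|\mathcal K^mb\|_\infty\to0$ as $m\to\infty$.

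Take $G(\pi)=\langle\pi\otimes\pi,b\rangle$ and apply Proposition \ref{prop:invariance} $m$ times. We obtain
\[
\limsup_{N\to\infty}\int_0^T\E\sum_\Lambda\frac{n_\Lambda}N\langle\pi_\Lambda\otimes\pi_\Lambda,b\rangle^2\dd t\le T\|b\|_\infty\|\mathcal K^mb\|_\infty .
\]
Letting $m\to\infty$ and using the Cauchy--Schwarz inequality completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:failure}}

Suppose that $f_{N,1}(t)\rightharpoonup f(t)$ for all $t\in[0,T]$. We first show that this forces convergence in entropy.

The solution $f$ satisfies
\[
\int f_t\log f_t+\nu_\infty\int_0^t\!\!\int4|\nabla_v\sqrt f|^2=\int f_0\log f_0 .
\]
Pinsker's inequality gives $f_{N,1}^0\to f_0$ in $L^1$. Since $\log f_0$ is bounded above, it follows that $\limsup\SN(0)\le\int f_0\log f_0$. Moreover, $\FI$ dominates the Fisher information of $f_{N,1}$, which is lower semicontinuous. By \eqref{eq:entropy} and Fatou's lemma,
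\[
\limsup_{N\to\infty}\SN(t)\le\int f_t\log f_t,\qquad t\le T .
\]

Fix $t$ and $\delta\in(0,1/2)$. Let $f^\delta=(1-\delta)f_t+\delta c(1+|v|^2)^{-2}$, where $c$ normalizes the mass. The function $\log f^\delta$ is continuous with logarithmic growth, and the second moments of $f_{N,1}$ are bounded. Hence
\begin{equation}\label{eq:entropic}
\limsup_{N\to\infty}\Ent\big(f_N(t)\,|\,(f^\delta)^{\otimes N}\big)\le\int f_t\log\frac{f_t}{f^\delta}\le-\log(1-\delta).
\end{equation}

For a bounded continuous function $\psi$ on $\R^3$, consider
\[
D=\frac1N\sum_\Lambda\Big|\sum_{i:X_i\in\Lambda}\psi(V_i)-N\int_{\Lambda\times\R^3}\psi f^\delta\Big| .
\]
Under $(f^\delta)^{\otimes N}$, this is the maximum of $2^{L^{-3}}=e^{o(N)}$ averages of bounded, centered, independent variables. Hoeffding's inequality gives $\log\E e^{\kappa ND}\le C\kappa^2N+o(N)$ for $\kappa>0$. By \eqref{eq:DV} and \eqref{eq:entropic} with $\kappa=\sqrt\delta$, we get $\limsup\E_{f_N}D\lesssim\sqrt\delta$.

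Let $\delta\to0$. For $x$ uniform on $\T^3$ and $\Lambda\ni x$, the finite measure $n_\Lambda\pi_\Lambda/(NL^3)$ therefore converges weakly in probability to $f(t,x,\cdot)$. Theorem \ref{thm:local} and Fatou's lemma now yield
\[
\int_0^T\!\!\int_{\{\rho_f>0\}}\frac{|\langle f(t,x,\cdot)\otimes f(t,x,\cdot),b\rangle|}{\rho_f(t,x)}\dd x\dd t=0
\]
for every $b$ as in that theorem. By continuity, $f(t,x,v)f(t,x,v_*)$ is constant on every collision sphere, for all $(t,x)$. A nonnegative integrable function with this property is a multiple of a Maxwellian \cite{CIP}. \qed

\subsection{Proof of Theorem \ref{thm:euler}}

We use the commutator estimate for periodic Riesz potentials of Chodron de Courcel--Rosenzweig--Serfaty \cite{CRS}. For $1\le s<3$, a Lipschitz vector field $u$ and distinct points, it states that
\begin{equation}\label{eq:commutator}
\mathcal C_N[u]=\frac12\iint_{x\ne y}(u(x)-u(y))\cdot\nabla g(x-y)\dd(\mu_N-1)^{\otimes2}
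\quad\text{satisfies}\quad
|\mathcal C_N[u]|\le C\|\nabla u\|_\infty\big(\WN+CN^{s/3-1}\big).
\end{equation}

Let $h_N(t)=\Ent(f_N(t)|f_t^{\otimes N})$, and consider the modulated free energy
\[
\EN(t)=h_N(t)+\frac{\lambda}{\theta(t)}\,\E\WN .
\]
By Proposition \ref{prop:partition}, $\EN=\Ent(f_N|\QN(f_t))+o(1)$, so $\EN(0)\to0$. By Lemma \ref{lem:lower},
\begin{equation}\label{eq:coercive}
h_N+\lambda|\E\WN|\le C\EN+o(1).
\end{equation}
In particular \eqref{eq:initial} holds, and it suffices to prove that $\sup_t\EN\to0$.

\emph{Step 1: evolution of the free energy.}
Put $P_i=V_i-u(t,X_i)$ and $H=\E[\frac12|P_1|^2+\lambda\WN]$. Then
\[
\EN=\SN+H/\theta+\tfrac32\log(2\pi\theta).
\]
It\^o's formula, the energy balance and \eqref{eq:euler} give
\[
H'=3\nu-\E[\nabla u(X_1):P_1\otimes P_1]+\E[P_1\cdot\nabla p(X_1)]+\lambda\,\E\,\mathcal C_N[u].
\]
We have replaced $\mu_N$ by $\mu_N-1$ in the last term, which is allowed because $\nabla\cdot u=0$.

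Expanding $\E|\nabla_{v_1}\log f_N+P_1/\theta|^2\ge0$ shows that $\FI\ge6/\theta-\E|P_1|^2/\theta^2$. Since $\theta'=2\nu$, the terms containing $\nu$ add up to
\[
-\nu\FI+\frac{6\nu}\theta-\frac{2\nu H}{\theta^2}\le-\frac{2\nu\lambda\,\E\WN}{\theta^2}\le o(1).
\]
By \eqref{eq:entropy}, \eqref{eq:commutator} and \eqref{eq:coercive}, we conclude that
\begin{equation}\label{eq:gronwall}
\EN(t)\le o(1)+C\int_0^t\EN+\int_0^t\frac1\theta\Big(\E[P_1\cdot\nabla p]-\E[\nabla u:P_1\otimes P_1]\Big)\dd r .
\end{equation}

\emph{Step 2: the pressure.}
Normalize $\int p=0$ and write $\tilde p=p/\theta$. Then
\[
\E[P_1\cdot\nabla\tilde p(X_1)]=\frac{\dd}{\dd t}\E\,\tilde p(X_1)-\E\,(\partial_t\tilde p+u\cdot\nabla\tilde p)(X_1).
\]
Both $\tilde p$ and $\partial_t\tilde p+u\cdot\nabla\tilde p$ are smooth with mean zero. For such a function $\phi$, Lemmas \ref{lem:lower} and \ref{lem:basic} give
\[
\E\Big|\int\phi\dd\mu_N\Big|\lesssim\big(\E\WN+CN^{s/3-1}\big)^{1/2}+o(1)\lesssim\lambda^{-1/2}+o(1).
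\]
As $a>0$, the pressure term in \eqref{eq:gronwall} is $o(1)$.

\emph{Step 3: the kinetic stress.}
Only the symmetric part $D$ of $\nabla u$ contributes, and $D$ is traceless. Replace $D(X_i)$ by its value $D_\Lambda$ at the center of the cube, at an expected cost $O(L)$. Let $\bar P_\Lambda$ be the mean of the $P_i$ in $\Lambda$. Then
\[
\sum_{X_i\in\Lambda}P_i\otimes P_i=n_\Lambda\bar P_\Lambda\otimes\bar P_\Lambda+\frac1{2n_\Lambda}\sum_{X_i,X_j\in\Lambda}(P_i-P_j)\otimes(P_i-P_j),
\]
and $P_i-P_j=V_i-V_j+O(L)$.

Let $0\le\chi\le1$ be continuous, compactly supported and equal to $1$ on $[0,1]$. The entries of
\[
b_A(v,v_*)=\chi\Big(\frac{|v|^2+|v_*|^2}{A^2}\Big)\Big(w\otimes w-\frac{|w|^2}3\,\mathrm{Id}\Big)
\]
have mean zero on every collision sphere. Also $(1-\chi)|w|^2\lesssim|v|^2\one_{|v|\ge A/2}+|v_*|^2\one_{|v_*|\ge A/2}$. Therefore, with a constant independent of $A$,
\[
\big|\E[\nabla u:P_1\otimes P_1]\big|\lesssim\E\sum_\Lambda\frac{n_\Lambda}N\Big(|\langle\pi_\Lambda\otimes\pi_\Lambda,b_A\rangle|+|\bar P_\Lambda|^2\Big)+\E\big[|V_1|^2\one_{|V_1|\ge A/2}\big]+O(L).
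\]

The term containing $b_A$ has time integral $o(1)$ by Theorem \ref{thm:local}. Under $f_t^{\otimes N}$ and given the positions, the vectors $\sqrt{n_\Lambda}\,\bar P_\Lambda$ are independent centered Gaussians with covariance $\theta\,\mathrm{Id}$. Thus \eqref{eq:DV} gives
\[
\E\sum_\Lambda\frac{n_\Lambda}N|\bar P_\Lambda|^2\lesssim h_N+\frac1{NL^3},\qquad
\E\big[|V_1|^2\one_{|V_1|\ge A/2}\big]\lesssim h_N+e^{-cA^2}.
\]

Inserting these bounds and \eqref{eq:coercive} into \eqref{eq:gronwall}, we find
\[
\EN(t)\le o(1)+Ce^{-cA^2}+C\int_0^t\EN ,
\]
with $C$ independent of $A$. Apply Gronwall's lemma, let $N\to\infty$, and then let $A\to\infty$. This proves the convergence of both entropies. The convergence of the marginals follows from the superadditivity of relative entropy and Pinsker's inequality. \qed

\end{document}
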